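# Minimal surfaces of every genus, and five minimal tori, for bumpy metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $S^3$ and $S^2\times S^1$, with any bumpy metric, contain closed embedded orientable minimal surfaces of every genus. More generally, a bumpy surface bundle over the circle with fibre of genus $h$ contains such surfaces of every genus $g\ge 2h$. We also prove White's conjecture on five minimal tori for all bumpy metrics on $S^3$. No curvature or symmetry assumption is made.

## 1. Introduction

Which closed surfaces can be minimally embedded in a given Riemannian three-manifold? Lawson [La] realized every genus in the round $S^3$. Manzano, Plehnert and Torralbo [MPT], building on [Ro, HTW], settled the question for the homogeneous products $\mathbb S^2\times\mathbb S^1(r)$. These constructions rely on symmetry. Without symmetry, the best results I know are the following.

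- Every Riemannian $S^3$ contains an embedded minimal sphere (Simon–Smith [Sm]). Wang and Zhou showed that it contains two [WZ2], and four if the metric is bumpy or has positive Ricci curvature [WZ1].
- White [W2] found an embedded minimal torus in $S^3$ when $\mathrm{Ric}>0$, and conjectured that every metric on $S^3$ has five. Chu and Li [CL] proved this when $\mathrm{Ric}>0$; see also Li–Wang [LW].
- Chu [Ch], using Chu–Li–Wang [CLW], realized every genus in $S^3$ when $\mathrm{Ric}>0$. He reports independent work of Ketover under the same assumption.
- Chu and Stern [ChS] showed that a generic closed three-manifold contains embedded minimal surfaces with an unbounded, unspecified sequence of genera.

A metric is *bumpy* if no closed minimal surface has a nonzero Jacobi field. Bumpy metrics are generic [W3]. To my knowledge, even one embedded minimal torus was not known to exist in every bumpy $S^3$. The obstacle is that min-max may produce stable surfaces with multiplicity.

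**Theorem A.** *Let $M$ be $S^3$, in which case put $h=0$, or a closed oriented surface bundle over $S^1$ with connected fibre of genus $h\geq 0$. Let $g\ge\max(1,2h)$. Give $M$ any metric in which every closed two-sided embedded stable minimal surface of genus at most $g/2$ is strictly stable. Then $M$ contains a closed connected embedded orientable minimal surface of genus exactly $g$.*

The hypothesis holds for all bumpy metrics, and vacuously when $\mathrm{Ric}>0$. Genus zero is classical [Sm, MSY], so every bumpy $S^3$ and every bumpy $S^2\times S^1$ contains every orientable genus.

The hypothesis cannot simply be deleted. A flat $T^3$ has no orientable minimal surface of genus $2$, since its Gauss map would be a branched cover of $S^2$ of degree one.

**Theorem B.** *Every bumpy metric on $S^3$ has at least five embedded minimal tori.*

I do not settle the case of metrics on $S^3$ with degenerate stable surfaces, and I do not treat non-orientable surfaces.

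**Method and credit.** In §3 we run min-max while ignoring surfaces that contain a tiny homologically nontrivial loop, and show that the outcome has full genus. In §4 we cut away stable surfaces and cap off the remaining piece. In §§5–7 we build families whose members cannot all acquire a tiny loop.

Several ideas come from earlier work.

- Cutting along stable surfaces and attaching cylinders is due to Song [So]; see also [WZ1].
- The perturbation that excludes multiplicity is from [WZ1].
- Detecting genus by short loops and their homology classes is from [CLW, Ch]. The family in §5 is a version of Chu's.
- The volume argument in §6 follows Hass–Thompson–Thurston [HTT]; see also [K2].
- The counting in §7 follows the strategy of [CL] and uses the canonical family of [MN1].

**Conventions.** Surfaces are closed, smooth, embedded and connected unless stated otherwise. We write $|S|$ for area and $[S]$ for the varifold. Homology has $\mathbb Z_2$ coefficients unless stated otherwise. A loop is *$\varepsilon$-small* if its image has diameter less than $\varepsilon$. A surface $S$ is *$\varepsilon$-thin* if some $\varepsilon$-small loop is nonzero in $H_1(S)$.

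## 2. Quoted results

Let $M$ be a closed oriented Riemannian three-manifold. A separating surface with a chosen side defines a *pair* $(V,\Omega)$, consisting of a varifold and a set. We also call limits of these, in the varifold and $L^1$ topologies, pairs. The pairs satisfying a given mass bound form a compact metric space. For $\psi\in C^\infty(M)$ put
$$\mathcal A^\psi(V,\Omega)=\|V\|(M)-\int_\Omega\psi .$$

A surface is *$\eta$-reducible* in an open set $U$ if, for every $\delta>0$, there is an isotopy supported in $U$ that raises $\mathcal A^\psi$ by less than $\delta$ at all times and finally lowers it by more than $\eta$. A sequence $S_n$ is *almost minimizing* in $U$ if, for some $\eta_n\to0$ and all large $n$, $S_n$ is not $\eta_n$-reducible in $U$.

An *$L$-chain* is a list of $L$ concentric annuli, each with inner radius more than four times the outer radius of the next.

**(Q1)** [WZ1, §§3–4] Let surfaces $S_n$ of genus $g$ converge to an $\mathcal A^\psi$-stationary pair $(V,\Omega)$. Suppose that, for each $p$, the sequence is almost minimizing in all sufficiently small annuli centred at $p$. Then:

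- locally $V$ is a sum of ordered $C^{1,1}$ graphs which, with alternating orientations, add up to $\partial\Omega$;
- moving the top graph up, or the bottom graph down, does not lower $\mathcal A^\psi$ to first order;
- the pair is stable wherever the sequence is almost minimizing.

If $\psi=0$, then $V=\sum m_i[\Gamma_i]$ for disjoint minimal surfaces $\Gamma_i$. If these are two-sided, then $\sum m_i\operatorname{genus}\Gamma_i\le g$ [K1]. For the form of almost minimality used here, see [CGK, Appendix] and [WZ1, §5].

**(Q2)** [WZ1, §5] Fix $\psi$ and $L$, and let $b_k\to0$. Take pairs as in (Q1) for $b_k\psi$, with bounded mass, each stable in some member of every $L$-chain. Then a subsequence converges as varifolds to a sum of disjoint minimal surfaces with multiplicities. The sheets converge in $C^{1,\alpha}_{\rm loc}$ away from a finite set.

**(Q3)** [W4], [MN2, Theorem 6.1] Let $\Gamma$ be a nondegenerate minimal surface of index $n$. There is a smooth family of $2$-Lipschitz diffeomorphisms $F_v$, $v\in\overline B^n$, with $F_0=\mathrm{id}$, such that $v\mapsto|F_v(\Gamma)|$ has negative definite Hessian. Moreover, $\max_v|F_v(S)|\ge|\Gamma|$ for every $S$ close enough to $\Gamma$ in the mod $2$ flat norm.

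**(Q4)** [MSY] Let $W$ be compact and oriented, with minimal or empty boundary. Let $\Sigma\subset W$ be an orientable surface, possibly disconnected. Minimizing in its isotopy class gives a collection of disjoint stable minimal surfaces in $W$ of total area at most $|\Sigma|$. The collection may be empty and may include boundary components. After disc surgeries, isotopy and deletion of components lying in balls, $\Sigma$ becomes a union of parallel copies of the two-sided ones and of boundaries of tubular neighbourhoods of the one-sided ones.

**(Q5)** [W5, Theorem 4] Suppose that the support of a stationary integral varifold lies on one side of a minimal surface $T$ and touches $T$. Then $T$ is open and closed in that support.

**(Q6)** [CS, W1] Minimal surfaces of genus $g$ and bounded area, in smoothly convergent metrics, subconverge to $m[\Gamma]$ for a minimal surface $\Gamma$. If $m=1$, the convergence is smooth. If $m\ge2$ and $\Gamma$ is two-sided, then $\Gamma$ is stable and $m\operatorname{genus}\Gamma\le g$.

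From now on, call a metric *generic* if it is bumpy and the areas of its minimal surfaces are linearly independent over $\mathbb Q$. Such metrics are $C^\infty$-dense [W3], [MN2, §8].

## 3. A min-max theorem with exact genus

Fix $g\ge1$, a compact manifold with corners $P$, and a bundle over $P$ whose fibre is the closed orientable surface of genus $g$. A *family* is a $C^\infty$-continuous choice of embeddings of the fibres into $M$, with separating images $S_z$, $z\in P$.

A *loop condition* consists of a closed set $P'\subset P$ and a prescribed type of tuple of at most $2g+2$ loops in the fibres, invariant under local transport. It *holds at scale $\varepsilon$* if each $S_z$, $z\in P'$, has such a tuple consisting of $\varepsilon$-small loops. We use only three types:

- a specified curve;
- any homologically nontrivial loop;
- any $k$ disjoint, homologically independent loops.

A *scheme* consists of finitely many loop conditions, a closed set $P_0\subset P$, constants $0<a<\Lambda$, and a set of *initial families*. Its *constraints at scale $\varepsilon$* are that the loop conditions hold at scale $\varepsilon$, that $|S_z|<\Lambda$ on $P$, and that $|S_z|<a$ on $P_0$. We require that, for each $\varepsilon$, some initial family obeys these constraints and has all areas below $\Lambda-1$.

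A family is *$\varepsilon$-admissible* if it is homotopic to an initial family through families obeying the constraints at scale $\varepsilon$.

An open set in $P$ is *untwisted* if the local system $H_1(S_z;\mathbb Z)$ is trivial over it. A scheme is *$l$-essential* if, for some $\varepsilon_0>0$ and every $\varepsilon_0$-admissible family, the set $\{z:S_z\text{ is not }\varepsilon_0\text{-thin}\}$ cannot be covered by $l$ untwisted open sets. For $l=0$ this says that the set is nonempty, and we call the scheme *essential*.

**Theorem 3.1.** *Let the metric be generic. Suppose that every minimal surface of area at most $\Lambda$ separates $M$, has area greater than $a$, and is unstable if its genus is at most $g/2$. If the scheme is essential, then $M$ contains a minimal surface of genus $g$ and area less than $\Lambda$. If $g=1$ and the scheme is $l$-essential, then $M$ contains at least $l+1$ such surfaces.*

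We assume these hypotheses for the rest of the section.

### 3.1. Surfaces near a surface of multiplicity one

**Lemma 3.2.** *Let $\Gamma=\partial\Omega$ be a surface or be empty.*

*(a) Suppose that $\Gamma$ is empty or has genus less than $g$. For each $\varepsilon$, all genus $g$ surfaces close enough to $([\Gamma],\Omega)$ are $\varepsilon$-thin.*

*(b) If $\operatorname{genus}\Gamma=g=1$, then $([\Gamma],\Omega)$ has a neighbourhood $U$ such that $\{z:S_z\in U\}$ is untwisted for every family.*

*Proof.* (a) Let $(S_n,\Omega_n)$ converge to the pair. Choose a triangulation of mesh less than $\varepsilon/2$, transverse to $\Gamma$, such that $\Gamma$ meets each edge at most once and each tetrahedron in at most one normal disc. Take a smooth finite-dimensional family $\Psi_w$ of diffeomorphisms near the identity such that $w\mapsto\Psi_w(p)$ is a submersion for each $p$. Choose $w$ at random, with a smooth compactly supported density.

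Let $e$ be an edge. By the coarea formula, the mean of $\#(S\cap\Psi_we)$ is the integral over $S$ of a continuous function of point and tangent plane. Hence the mean of
$$\#(S_n\cap\Psi_we)-\#(\Gamma\cap\Psi_we)$$
tends to zero. This integer is always at least $-1$. With probability tending to one, each vertex lies in $\Omega_n$ exactly when it lies in $\Omega$, and then the integer is nonnegative. So it vanishes for every edge with probability tending to one.

For large $n$, fix such a $w$ with $S_n$ transverse to the triangulation. Then $S_n$ meets each triangle in the same pattern of arcs as $\Gamma$, together with some circles.

Suppose that $S_n$ is not $\varepsilon$-thin. Then these circles separate $S_n$, and all pieces of $S_n$ in tetrahedra are planar. Cut along the circles and cap with discs. This preserves total genus, and it yields spheres together with a copy of $\Gamma$. That is a contradiction.

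(b) Let $N_r$ be the tubular $r$-neighbourhood of $\Gamma$, with $r$ small and fixed. For $S$ close to $\Gamma$, the coarea formula gives radii $\rho$ in both $(r/2,r)$ and $(r,2r)$ for which $S\cap\partial N_\rho$ has tiny length. Cap $S\cap N_\rho$ with abstract discs. The projection to $\Gamma$ extends over the caps, and it has degree $\pm1$ by the $L^1$ closeness of the sides.

The capped surface therefore has total genus one. Hence $H_1(S\cap N_\rho;\mathbb Z)\to H_1(S;\mathbb Z)$ is onto, and the projection factors through an isomorphism $H_1(S;\mathbb Z)\to H_1(\Gamma;\mathbb Z)$.

Use the smaller radius for surjectivity and the larger one for the factorization. Both statements then hold for $\rho=r$. They determine the isomorphism uniquely, so it is locally constant in $S$. ∎

### 3.2. Critical pairs

Fix a large $L$, depending only on the scheme and specified in Lemma 3.4. Choose a $C^1$-dense sequence $X_i$ of smooth vector fields. Enumerate the *rational* $L$-chains, meaning those with rational radii and centre in a fixed countable dense set.

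Let $K_n^\psi$ be the set of genus $g$ surfaces with a side, of area at most $\Lambda+1$, such that:

- $|\delta\mathcal A^\psi(X_i)|\le1/n$ for $i\le n$;
- each of the first $n$ rational chains has a member in which the surface is not $1/n$-reducible.

These sets decrease with $n$. Put $K^\psi=\bigcap_n\overline{K_n^\psi}$.

Every element of $K^\psi$ satisfies the hypotheses of (Q1) and is stable in some member of every $L$-chain. To see this, write it as a limit of $S_n\in K_n^\psi$; the limit is stationary. After passing to a diagonal subsequence, $S_n$ is almost minimizing in some member of each rational chain. By slightly enlarging annuli, the same holds for every chain. If almost minimality failed in arbitrarily small annuli about one point, then $L$ of those annuli would form a chain, which is impossible.

**Lemma 3.3.** *(a) Each element of $K^0$ with mass in $(0,\Lambda]$ has $V=m[\Gamma]$, where $\Gamma$ is connected and $m\operatorname{genus}\Gamma\le g$.*

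*(b) If $m\ge2$ here and $c=m|\Gamma|$, then there is $\psi$ with $\int_M|\psi|\le1$ such that, for all small $b>0$, no element of $K^{b\psi}$ has mass in $[c-5b,c+5b]$.*

*Proof.* (a) If there were two components, one of them would have genus at most $g/2$ by (Q1). It is homologically nontrivial in the region between the two. So (Q4) gives a stable minimal surface of genus at most $g/2$ and area at most $\Lambda$, contrary to hypothesis.

(b) Here $\operatorname{genus}\Gamma\le g/2$, so $\Gamma$ is unstable. Let $\varphi>0$ be its first Jacobi eigenfunction, with eigenvalue $\lambda<0$. Choose $\psi$ with $\int_M|\psi|\le1$, $\int_\Gamma\psi\varphi=0$ and $\psi|_\Gamma\not\equiv0$.

Suppose the claim fails along $b=b_k\to0$. By (Q2) and independence of areas, the corresponding pairs converge to $m[\Gamma]$, sheetwise away from a finite set $Y$. Put $D_r=\Gamma\setminus \overline{B_r(Y)}$. Its first Dirichlet eigenpair $(\lambda_r,\varphi_r)$ tends to $(\lambda,\varphi)$ as $r\to0$. All eigenfunctions are taken positive and $L^2$-normalized.

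Over $\overline{D_r}$ the sheets are graphs $u^1\le\dots\le u^m$ tending to $0$ in $C^1$. Put $w=u^m-u^1\geq 0$. Let $E(u)$ be the first variation of area of a graph. Let $\Psi(u)$ be $\psi$ times the volume density along the graph. By (Q1) there is a sign $s$, which we may take independent of $k$, such that for all test functions $\zeta\ge0$,
$$E(u^m)\zeta\ge sb\int\Psi(u^m)\zeta,\qquad -E(u^1)\zeta\ge(-1)^msb\int\Psi(u^1)\zeta.\tag{1}$$

We have $E(u^m)\zeta-E(u^1)\zeta=Q_k(w,\zeta)$, where $Q_k$ is the Hessian of area averaged between the two graphs. This form is symmetric, and its coefficients converge uniformly to those of the index form of $\Gamma$.

Let $(\mu,\zeta)$ be the first Dirichlet eigenpair of $Q_k$ on a smooth subdomain of $D_r$. Test its equation with $w\min(1,\zeta/t)$ and let $t\to0$. This gives $Q_k(w,\zeta)\le\mu\int w\zeta$. Hence
$$\mu\int w\zeta\ \ge\ sb\int\big(\Psi(u^m)+(-1)^m\Psi(u^1)\big)\zeta.\tag{2}$$
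On a fixed subdomain, $\mu$ and $\zeta$ converge to the eigenpair of the index form, with $\zeta$ bounded and converging locally uniformly.

*Suppose $m$ is odd.* The right side of (2) is at least $-Cb\int w\zeta$. On $D_r$ with $r$ small, $\mu\to\lambda_r<0$, so $w\equiv0$. Thus all sheets equal one graph $u$, and (1) gives $E(u)=sb\Psi(u)$. Stationarity of the whole pair gives $mE(u)=sb\Psi(u)$. So $\Psi(u)\equiv0$, which is false for small $r$ and large $k$.

*Suppose $m$ is even.* On $D_r$, inequality (2) gives
$$\limsup_k\ b^{-1}\!\int w\zeta\ \le\ \frac{2}{|\lambda_r|}\Big|\int\psi\varphi_r\Big| .$$
The right side tends to $0$ with $r$. So $\int_Bw=o(b)$ for every disc $B\Subset\Gamma\setminus Y$. Since $\psi|_\Gamma$ changes sign, we can choose $B$ with $s\psi>0$ on $\overline B$. Then (2) on $B$ says that $o(b)$ is at least a positive multiple of $b$, a contradiction. ∎

### 3.3. Deformations that keep loops small

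**Lemma 3.4.** *Let $\mathcal Z$ be a compact set of pairs disjoint from $K^\psi$. There is $\eta>0$ with the following property. Take a family with areas below $\Lambda$, a compact set $Z\subset P$ over which $S_z\in\mathcal Z$, an open set $O\supset Z$, and $\delta>0$. If $\psi\ne0$, assume that sides are chosen continuously over $O$. Then there is a deformation by ambient isotopies, constant outside $O$, such that:*

1. *$\mathcal A^\psi$ rises by less than $\delta$ at all times;*
2. *$\mathcal A^\psi$ finally drops by at least $\eta$ on $Z$;*
3. *if the loop conditions of the scheme and one further given loop condition hold initially at scale $\varepsilon$, then they hold throughout at scale $10\varepsilon$.*

The point is that $\eta$ does not depend on $\varepsilon$.

*Proof.* Choose $n$ so that a neighbourhood of $\mathcal Z$ misses $K_n^\psi$.

*First stage.* Let $\alpha=(\delta\mathcal A^\psi(X_i))_{i\le n}$, evaluated at $S_z$. Let $\chi$ be a cutoff supported in $O$ and equal to $1$ on $Z$. Flow $S_z$ along the fixed field $-\chi(z)\sum\alpha_iX_i$. The vector $\alpha(t)$ of first variations at time $t$ satisfies $|\alpha(t)-\alpha|\le Ct\chi|\alpha|$.

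So there is a time $t_0$, independent of the family, up to which the following hold. The flow is $2$-Lipschitz and does not raise $\mathcal A^\psi$. We have $|\alpha(t)|\le2|\alpha|$. The surfaces over $Z$ stay outside $K_n^\psi$ and have area at most $\Lambda+1$.

At time $t_0$ the drop on $Z$ is at least $t_0|\alpha|^2/2$. This is at least $t_0/8n^2$, except on the compact set $Z'\subset Z$ where $|\alpha(t_0)|\le1/n$. For $z\in Z'$, the new surface is $1/n$-reducible in every member of some chain.

*Second stage.* Embed $P$ in a Euclidean space and cover it by slightly enlarged cubes of a fine grid. Each cube meets at most $D$ others, where $D$ depends only on $P$. Given $\delta'>0$, compactness lets us take the grid so fine that the following hold.

- Each cube meeting $Z'$ lies in $O$ and has a chain attached to it. Each annulus of that chain supports an isotopy which, for all parameters in the cube, raises $\mathcal A^\psi$ by less than $\delta'$ and finally lowers it by more than $1/n$.
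- Each cube meeting the closed set of a loop condition has one tuple of loops that serves throughout the cube. The *trace* of such a loop, meaning the union of its images over the cube, has diameter less than $3\varepsilon$.

From the chain of each cube, delete the outermost annulus meeting each trace belonging to that cube or to a neighbour. The number of deletions is bounded in terms of the scheme. We fix $L$ so that at least $2^D$ annuli remain.

A set of diameter less than $3\varepsilon$ can meet two annuli of a chain only if the inner one has outer radius less than $\varepsilon$. So every remaining annulus that meets one of these traces has diameter less than $2\varepsilon$.

Next we select one annulus per cube so that neighbouring cubes get disjoint annuli, following Pitts [Pi]. Consider two chains of even length. Let $r\le r'$ be the outer radii of their inner halves. If the centres are at distance at least $2r'$, the inner halves are disjoint. Otherwise the inner half of the first is disjoint from the outer half of the second. Halving once for each pair of neighbours gives the selection.

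For each $z$, run the selected isotopies of the cubes containing $z$. Multiply their times by cutoffs supported in the cubes, chosen so that at each point of $Z'$ some cutoff equals $1$. The supports in $M$ are disjoint, so the changes in $\mathcal A^\psi$ add. For small $\delta'$ this gives 1 and 2. Each point of a chosen loop moves by less than $2\varepsilon$, which gives 3. ∎

We say that the further loop condition in 3 is *protected*.

### 3.4. Proof of Theorem 3.1

Call a family *$(i,t,\varepsilon)$-good* if it is $\varepsilon$-admissible and, outside some union of $i$ untwisted open sets, all its members of area at least $t$ are $\varepsilon$-thin. Write $P^*$ for the complement of that union. For $0\le i\le l$, put
$$c_i=\inf\{t:\text{ for every }\varepsilon>0\text{ there is an }(i,t,\varepsilon)\text{-good family}\}.$$
Then $c_i\le\Lambda-1$. Surfaces of very small area are $\varepsilon_0$-thin by Lemma 3.2(a), so essentiality gives $c_i>0$. Fix $i$ and put $c=c_i$. All neighbourhoods of pairs below are invariant under exchanging sides.

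**Step 1: $c$ is critical.** Let $U$ be an open set containing all elements of $K^0$ of mass $c$. Apply Lemma 3.4, with $\psi=0$, to the pairs outside $U$ of mass close to $c$. We obtain $\eta(U)>0$ with this property:

> $(\star)$ Any family with areas below $\Lambda$ can be deformed so that each member outside $U$ of area at most $c+\eta(U)$ ends with area at most $c-\eta(U)$. Areas rise arbitrarily little, and conclusion 3 of Lemma 3.4 holds.

In particular, $\varepsilon$-admissible families become $10\varepsilon$-admissible.

If we could take $U=\emptyset$, we would apply $(\star)$ to $(i,c+\eta,\varepsilon)$-good families, protecting thinness on $\{z\in P^*:|S_z|\ge c+\eta\}$. This would give $c_i<c$.

So $c=m|\Gamma|$ as in Lemma 3.3. By independence of areas, the only possible critical pairs of mass $c$ are $(m[\Gamma],\Omega)$ and $(m[\Gamma],M\setminus\Omega)$, where $\partial\Omega=m\Gamma$ mod $2$.

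**Step 2: $m=1$.** Suppose $m\ge2$. Let $U$ be a small neighbourhood of these two pairs, and take $\psi$ from Lemma 3.3(b). Fix a small $b<\frac1{10}\min(\eta(U),\,c-a,\,1)$.

Take an $(i,c+b,\varepsilon)$-good family, and put
$$T=\{z\in P^*:|S_z|\ge c+b\},\qquad Y=\{z\in P^*:|S_z|\le c+b,\ S_z\in\overline U\}.$$
Near $Y$ we choose continuously the side close to $\Omega$. We protect thinness on $T$ throughout.

After applying $(\star)$, the areas on $P^*\setminus(T\cup Y)$ are at most $c-10b$, and $\mathcal A^{b\psi}<c+3b$ on $Y$.

Now apply Lemma 3.4 repeatedly for $b\psi$, with $\mathcal Z=\{|\mathcal A^{b\psi}-c|\le3b\}$ and $Z=\{z\in Y:S_z\in\mathcal Z\}$. Each time, take $O$ close to $Z$ and $\delta$ tiny. After a number of steps independent of $\varepsilon$, we have $\mathcal A^{b\psi}<c-2b$ on $Y$.

These steps move only members of area within $5b$ of $c$, and they raise no area by as much as $3b$ in total. So the area constraints survive, and all areas on $P^*\setminus T$ end below $c-b$. As $\varepsilon$ was arbitrary, $c_i\le c-b$, a contradiction.

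**Step 3: $\Gamma$ has genus $g$.** Suppose its genus is smaller. By (Q3) there are $\kappa>0$ and a neighbourhood $U_1$ of the two pairs such that, for $S\in U_1$, the function $v\mapsto|F_v(S)|$ has Hessian at most $-2\kappa$ and maximum at least $c$. If also $|S|<c$, its gradient $\xi(S)$ at $0$ is therefore nonzero.

Fix a cutoff $\chi$ supported in $U_1$ and equal to $1$ near the two pairs. For $|S|<c$, put $v(S)=-\chi(S)\xi/|\xi|$. Then
$$|F_{tv(S)}(S)|\le|S|-\kappa t^2\chi(S)^2\qquad(0\le t\le1).$$
All the surfaces $F_{v(S)}(S)$ avoid some fixed neighbourhood $U_2$ of the two pairs. Otherwise, along some sequence, the inequality would give $\chi(S)\to0$. Then $S\to\Gamma$, so $\chi(S)=1$, which is absurd. If $\Gamma$ has index zero, simply take $U_2=U_1$ and $F_v=\mathrm{id}$.

Given $\varepsilon$, Lemma 3.2(a) gives a neighbourhood $U$ of the two pairs such that all genus $g$ surfaces in $\overline U$ are $\varepsilon$-thin. Take an $(i,c+\eta(U),\varepsilon)$-good family, and put
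$$Y=\{z\in P^*:S_z\notin U,\ |S_z|\le c+\eta(U)\}.$$
The members over the closure of $P^*\setminus Y$ are $\varepsilon$-thin, and we protect this. We make three deformations.

- Apply $(\star)$ with $U$. The areas on the compact set $Y$ become less than $c$.
- Apply $F_{tv(S_z)}$. To define this continuously on all of $P$, replace $|\xi|$ by $\max(|\xi|,\mu)$, with $\mu>0$ so small that nothing changes on $Y$. No area rises, and diameters at most double. The members over $Y$ now lie outside $U_2$.
- Apply $(\star)$ with $U_2$.

The result is $(i,c-\frac12\eta(U_2),200\varepsilon)$-good. Since $U_2$ does not depend on $\varepsilon$, this contradicts the definition of $c$.

**Step 4: counting.** If $g=1$, take $U$ from Lemma 3.2(b). Add $\{z:S_z\in U\}$ to the $i$ untwisted sets, and apply $(\star)$ as in Step 1. This gives $c_{i+1}<c_i$. So $c_0,\dots,c_l$ are the areas of distinct minimal tori. ∎

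## 4. Removing stable surfaces

A *compression body* is obtained from $F\times[0,1]$, with $F$ orientable of positive genus, by attaching $2$-handles to $F\times\{0\}$ and filling in spheres. We write $\partial_+=F\times\{1\}$, and $\partial_-$ for the rest of the boundary. Products and handlebodies are allowed.

We use the following standard facts [Bo].

- A compression body is irreducible and embeds in $S^3$.
- Each incompressible surface of positive genus in it is parallel to a component of $\partial_-$.
- In a compact orientable irreducible manifold, each boundary component of positive genus is $\partial_+$ of a compression body with incompressible $\partial_-$.

Write $\hat N$ for $N$ with its boundary spheres filled by balls. A *block* is a compact connected Riemannian three-manifold $N$ with stable minimal or empty boundary, such that $\hat N$ is $S^3$ or a compression body with $\operatorname{genus}\partial_+\le g/2$. Every surface in a block is two-sided and separating.

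In Theorem A we have an initial block. It is either $S^3$ itself, or the product obtained by cutting $M$ along a stable fibre supplied by (Q4).

**Lemma 4.1.** *Under the hypothesis of Theorem A, every block inside the initial block contains a block $N$ whose interior has no stable minimal surface of genus at most $g/2$.*

*Proof.* Suppose a block $N$ has such a surface $T$ in its interior. We find a strictly smaller block.

If $T$ is a sphere, take the part of $N$ in a ball that $T$ bounds in $\hat N$. So assume that $N$ has no interior stable sphere. If $T$ is incompressible in $\hat N$, take the part of $N$ in the product region between $T$ and $\partial_-$.

Otherwise $T$ compresses in $\hat W$, where $W$ is one side of $T$ in $N$. The manifold $\hat W$ is irreducible, since otherwise (Q4) would give an interior stable sphere. Let $C\subset\hat W$ be the compression body of $T$ with incompressible $\partial_-C$, and apply (Q4) in $W$ to $\partial_-C$. By incompressibility and irreducibility, $\partial_-C$ is isotopic in $\hat W$ to a union of copies of stable surfaces.

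These surfaces have smaller genus than $T$. No two coincide, because they separate and $C$ is connected. Together with $T$ they therefore bound a smaller block. If $\partial_-C$ is empty, this block is $W$.

It remains to exclude an infinite chain $N_1\supsetneq N_2\supsetneq\cdots$. By Schoen's curvature estimate for stable surfaces, the boundaries have uniformly bounded second fundamental form. Fix $i$ so that $\operatorname{vol}(N_i\setminus N_j)$ is tiny for all $j>i$.

In each component of $\overline{N_i\setminus N_j}$, every boundary point then faces a nearby, almost parallel boundary sheet. So the component is an interval bundle with short fibres, and it is a product because there are no one-sided surfaces. Only one of its two boundary components lies in $\partial N_j$, since surfaces separate. The other lies in $\partial N_i$.

Hence every component of every $\partial N_j$ has area at most $2|\partial N_i|$. Infinitely many distinct components then converge smoothly to a stable surface of genus at most $g/2$. This contradicts its strict stability. ∎

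Fix $N$ as in Lemma 4.1. From now on, $h\le g/2$ denotes the genus of $F=\partial_+\hat N$. If $\hat N=S^3$, put $h=0$ and $F=S^2$.

**Lemma 4.2.** *There are closed manifolds $M_j\supset N$ with generic metrics, converging smoothly to the given metric on compact subsets of $\operatorname{int}N$, such that:*

1. *$M_j\cong S^3$ if $h=0$, and $M_j\cong\#_h(S^2\times S^1)$ otherwise. If $h\geq1$, then $M_j$ contains a neck $F\times[1,j]$ that is uniformly bi-Lipschitz to a product with a fixed metric on $F$.*
2. *There is a Heegaard foliation $\sigma:F\times(0,1)\to M_j$ whose leaves have area less than a constant $A_0$ independent of $j$. At both ends the leaves collapse onto spines, which are points if $h=0$, with area tending to zero. The slices of the neck in 1 are leaves.*
3. *For each $\Lambda$, some compact subset of $\operatorname{int}N$ contains all minimal surfaces in $M_j$ of area at most $\Lambda$, for all large $j$.*

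*Proof.* *Construction.* Let $T$ be a boundary component. It is strictly stable, so its first eigenfunction gives a collar $T\times[-\delta,0]$, with $T$ at $t=0$, in which the metric is
$$\lambda^2dt^2+e^{\omega}q_t.$$
Here the area form of $q_t$ is independent of $t$. The function $\kappa=\partial_t\omega$ is negative for $t<0$ and zero at $t=0$.

Extend $\lambda$ and $q_t$ smoothly to $t\ge0$, making them independent of $t$ for $t\ge1$. Let $\chi$ be a cutoff equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. On $T\times[-\delta,j]$ replace $\omega$ by $\omega_j$, where $\omega_j=\omega$ at $t=-\delta$ and
$$\partial_t\omega_j=\chi(jt)\kappa-(1-\chi(jt))j^{-2}<0 .$$

Take a handlebody in $\mathbb R^3$ with strictly mean convex boundary diffeomorphic to $T$ [LM]. Scale it so that its boundary area form is pointwise less than half that of $T$. Attach it through $T\times[j,j+1]$, interpolating $\lambda$, $q_t$ and $\omega$ separately so that $\partial_t\omega<0$. This can be done uniformly in $j$. Every slice now has nonzero mean curvature vector pointing away from $N$.

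Do this for all boundary components. If $h\ge1$, then $N$ together with all caps except the one on $F$ is a handlebody. We glue the last cap so that $M_j$ is its double. Finally, perturb to a generic metric. Make the perturbation so small that the slices stay strictly mean convex and $|x|^2$ stays strictly convex on the Euclidean pieces. This gives 1.

*Proof of 2.* Each of the two handlebodies has a Morse function with critical points of index $0$ and $1$ only. We can take it to depend only on $t$ along the necks and to have level sets independent of $j$ elsewhere. So its level sets have uniformly bounded area. Adding sufficiently thin tubes about a spine to the sublevel sets gives the foliation, at an area cost less than $1$. The cap on $F$ has its spine in its Euclidean piece, so no tubes run through that neck.

*Proof of 3.* Let $\Gamma_j\subset M_j$ be minimal with $|\Gamma_j|\le\Lambda$. By the maximum principle, $\Gamma_j$ meets $N$ minus the open collars. The metrics have uniformly bounded geometry, so the monotonicity formula bounds the diameter of $\Gamma_j$.

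The metrics converge in $C^1_{\rm loc}$ to a metric on $N\cup(\partial N\times[0,\infty))$. It equals the original metric on $N$, it is smooth for $t>0$, and its slices with $t\ge0$ are minimal. A subsequence of $\Gamma_j$ converges, as varifolds and in Hausdorff distance, to a stationary integral varifold. Its support is compact, connected, and meets $\operatorname{int}N$.

Suppose the support meets $\{t\ge0\}$. Apply (Q5) to the farthest slice that it touches, using the original metric if this slice is in $\partial N$. That slice is then open and closed in the support, which is impossible. So every such limit lies in $\operatorname{int}N$, and 3 follows. ∎

**Corollary 4.3.** *Fix $\Lambda$. For large $j$ and small $a$, the manifold $M_j$ satisfies the geometric hypotheses of Theorem 3.1. Any genus $g$ minimal surfaces $\Gamma_j\subset M_j$ of area at most $\Lambda$ subconverge smoothly to a genus $g$ minimal surface in $\operatorname{int}N$.*

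*Proof.* Surfaces in $N$ separate $M_j$. Stable minimal surfaces of genus at most $g/2$ and area at most $\Lambda$ would subconverge to such a surface in $\operatorname{int}N$, contrary to Lemma 4.1. That lemma also excludes the case $m\ge2$ of (Q6). ∎

To prove Theorem A, it now suffices to construct an essential scheme in $M_j$, for large $j$, with $\Lambda=2A_0+2$.

## 5. Doubles, and the case $h=0$

### 5.1. Doubling a leaf

Put $k=g-2h+1\ge1$. Let $C\subset F$ be an embedded circle parametrized by $\mathbb R/\mathbb Z$. Starting at $0$, divide it into $2k$ consecutive arcs with parameter lengths $x_1,\dots,x_{2k}\ge0$.

For a tiny $\nu>0$, replace each $x_i$ by $(1-2k\nu)x_i+\nu$. Thicken the odd arcs to very narrow disjoint discs, called *holes*. The *double at level $\tau$* is the boundary of
$$\sigma\big((F\setminus\text{holes})\times[\tau,\tau+\nu]\big),$$
with corners rounded. It has genus $2h+k-1=g$ and area less than $2A_0+1$.

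For odd $i$, let $\gamma_i$ be the curve around the corresponding hole. For even $i$, let $\gamma_i$ be the boundary of the vertical rectangle over the $i$-th arc; it encircles the *bridge* between two holes. Only cyclically consecutive curves meet, and they cross once at each common endpoint of their arcs. As $\nu\to0$, the curve $\gamma_i$ converges to the $i$-th arc. In particular it becomes small if $x_i=0$.

Below, parameters at whose endpoints a leaf or a circle collapses are restricted to $[\nu',1-\nu']$ and then rescaled to $[0,1]$. The initial families are those with $\nu\ll\nu'$ both sufficiently small. Over a contractible parameter space we identify all the doubles, with their curves, with one abstract surface $S$.

### 5.2. The spherical scheme

Let $h=0$, so that $2k=2g+2$. Let $\Delta$ be the simplex of all $x$, let $Q=[0,1]^2$, and put $P=\Delta\times Q$. For $q=(s,\tau)\in Q$, take the double at level $\tau$, where $C$ is the circle of latitude at height $s$.

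Write $\Theta(q,\theta)\in M_j$ for the point with parameter $\theta$ on this circle, before the truncation by $\nu'$. The circles over $\partial Q$ are points. After collapsing them, $\Theta$ becomes a map $S^3\to M_j$ of degree one.

The loop conditions say that $\gamma_i$ is small on $P_i=\{x_i=0\}\cup(\Delta\times\partial Q)$. We take $P_0=\emptyset$.

**Proposition 5.1.** *This scheme is essential.*

*Proof.* Identify $M_j$ with the round sphere, so that nearby points span geodesic simplices. Let $\varepsilon_0$ be small. Suppose that all members of some $\varepsilon_0$-admissible family are $\varepsilon_0$-thin.

**Step 1: a covering argument.** The classes $\gamma_1,\dots,\gamma_{2g}$ form a basis of $H_1(S)$, and
$$\gamma_{2g+1}=\gamma_1+\gamma_3+\dots+\gamma_{2g-1},\qquad\gamma_{2g+2}=\gamma_2+\gamma_4+\dots+\gamma_{2g}.$$
Define the *colour* of a nonzero class to be the largest index in its expansion in this basis. Let $U_i$ be the open set of $z$ for which $S_z$ has an $\varepsilon_0$-small loop of colour $i$. The $2g$ sets $U_i$ cover $P$.

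In $\Delta$, put $W_i=\{x_i=0\}$ for $i\le2g-2$, and
$$W_{2g-1}=\{x_{2g-1}x_{2g+1}=0\},\qquad W_{2g}=\{x_{2g}x_{2g+2}=0\}.$$
The sets $V_i=(W_i\times Q)\cup(\Delta\times\partial Q)$ cover $\partial P\cong S^{2g+2}$, and $V_i\subset U_i$. In a fine triangulation, choose subcomplexes $E_i$ covering $P$ with $V_i\subset E_i\subset U_i$. Put $V=\bigcap V_i$ and $E=\bigcap E_i$.

For $n=1,\dots,2g-1$, apply Mayer–Vietoris to the two sets
$$V_1\cap\dots\cap V_n\qquad\text{and}\qquad V_1\cap\dots\cap V_{n-1}\cap(V_{n+1}\cup\dots\cup V_{2g}).$$
Both are contractible. Indeed, the corresponding subsets of $\Delta$ are cones, with apexes at the vertices $x_{2g}=1$ and $x_n=1$ respectively. So the connecting maps compose to an isomorphism $H_{2g+2}(\partial P)\to H_3(V)$.

The same construction for the $E_i$ gives a map $H_{2g+2}(P)=0\to H_3(E)$. By naturality, **the map $H_3(V)\to H_3(E)$ is zero.**

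**Step 2: the position of the handles.** Over $E$ there are small loops of every colour, and these span $H_1(S)$. Subdivide $E$ finely. At each vertex choose at most $2g+2$ spanning loops that are small throughout its star. At a vertex $z\in V$, choose exactly those $\gamma_i$ for which $z\in P_i$.

For a simplex $\varsigma$, collect the loops of its vertices. Group them into *clusters*, the connected components of their union in $S$. Each cluster has image of diameter $O(\varepsilon_0)$. Distinct clusters span subspaces of $H_1(S)$ that are orthogonal for the intersection form.

Put $e=\gamma_{2g}$ and $e'=\gamma_{2g+1}$. Decompose $e=\sum e_K$ and $e'=\sum e'_K$ over the clusters $K$, and define the weight
$$\operatorname{wt}(K)=e_K\cdot e'_K=e\cdot e'_K=e_K\cdot e'\in\mathbb Z_2 .$$
These equalities show that the weight does not depend on the decompositions. It is additive when clusters merge, and the weights sum to $e\cdot e'=1$.

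For each cluster $K$ of $\varsigma$, choose a point $p(K)$ in its image at the barycentre of $\varsigma$. Send a simplex $\varsigma_0<\dots<\varsigma_n$ of the barycentric subdivision to the singular chain
$$\sum_{K_0}\operatorname{wt}(K_0)\,[p(K_0),\dots,p(K_n)] .$$
Here $K_0$ runs over the clusters of $\varsigma_0$, and $K_i$ is the cluster of $\varsigma_i$ containing $K_0$. By additivity of the weights this is a chain map. It induces a homomorphism $H_3(E)\to H_3(M_j)$.

**Step 3: this homomorphism is nonzero on $H_3(V)$.** Over $V$, the construction can be carried out along the whole admissible homotopy. So we may compute with an initial family.

For a simplex of $V$, the chosen curves omit at most one of $\gamma_{2g-1},\gamma_{2g+1}$, at most one of $\gamma_{2g},\gamma_{2g+2}$, and no others. They form a single cluster unless $g\ge2$ and exactly $\gamma_{2g-1}$ and $\gamma_{2g+2}$ are omitted. In that case $\gamma_{2g}\cup\gamma_{2g+1}$ has weight $1$ and the other cluster has weight $0$. So there is always exactly one cluster of weight $1$, and the chain map is induced by a continuous map $p:V\to M_j$.

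The set $W=\bigcap W_i$ is a circle made of four edges. Define $\theta:W\to\mathbb R/\mathbb Z$ by $\theta=x_{2g-1}$ on the edge $x_{2g-1}+x_{2g+2}=1$, and by $\theta=0$ on the other three edges. This map has degree $\pm1$.

The cluster of weight $1$ lies near $\Theta(q,\theta(x))$. Over $\partial Q$ this expression does not depend on $x$. Hence $p$ is homotopic to the map $(x,q)\mapsto\Theta(q,\theta(x))$ on $V=(W\times Q)\cup(\Delta\times\partial Q)$. That map is nonzero on $H_3$, contradicting Step 1. ∎

## 6. The case $h\ge1$

Choose a nontrivial flat real line bundle $\mathbb L$ on $M_j\cong\#_h(S^2\times S^1)$, with holonomy $\pm1$. Since $F$ is a Heegaard surface, some simple closed curve $C\subset F$ has holonomy $-1$. This curve is nonseparating. We use it to form the doubles.

A small loop has trivial holonomy, so it defines a class in $H_1(S;\mathbb L)$ up to sign. The same holds for each $\gamma_i$.

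**The $2k$ classes $\gamma_i$ are independent in $H_1(S;\mathbb L)$.** Indeed, the odd curves are mutually disjoint, and so are the even ones. Up to signs, the twisted intersection matrix between the two groups is the cellular boundary matrix of $C$ with coefficients in $\mathbb L$, with holes as vertices and bridges as edges. This matrix is invertible because $H_*(C;\mathbb L)=0$.

In the neck, put $Y_1=F\times[2,j/3]$ and $Y_2=F\times[j/2,j-1]$. For $S=\partial\Omega$, define $v(S)\in\mathbb R^2$ using the product measure:
$$v_i(S)=\frac{\operatorname{vol}(\Omega\cap Y_i)}{\operatorname{vol}Y_i}-\frac12 .$$

**Lemma 6.1.** *Let $j$ be large and $\varepsilon_0$ small. Suppose that $S$ has genus $g$, that $|S|<\Lambda$, and that $v(S)=0$. Then:*

*(a) $S$ does not have $k$ disjoint $\varepsilon_0$-small loops that are independent in $H_1(S)$.*

*(b) The $\varepsilon_0$-small loops span a subspace of $H_1(S;\mathbb L)$ of dimension at most $2k-2$.*

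*(c) If $S$ is $\varepsilon_0$-thin, this subspace is nonzero.*

*Proof.* Consider any collection of at most $2k$ small loops. By the coarea formula, $S$ meets the slices of the neck in curves of tiny total length, except for a set of levels whose measure is bounded independently of $j$. By the isoperimetric inequality, each of the good slices lies almost entirely inside or almost entirely outside $\Omega$. Since $v=0$ and $j$ is large, both kinds occur in each $Y_i$. Choose one slice of each kind in each $Y_i$.

Project to $F$ the intersections of $S$ with these four slices, and those given loops that meet $Y_1\cup Y_2$. The projections lie in a union $D$ of small disjoint closed discs.

Let $S_i$ be the part of $S$ between the two slices in $Y_i$ that lies over $F\setminus D$. The projection $S_i\to F\setminus D$ is proper. It has degree $\pm1$, because each vertical segment has exactly one end in $\Omega$. So it is onto on $H_1$, and $\mathbb L$ is nontrivial on $S_i$.

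Let $\mathbb E$ be $\mathbb R$ or $\mathbb L$. Represent classes in $H^1(F;\mathbb E)$ by forms vanishing near $D$. Pull them back to $S_1$ or $S_2$ and extend by zero. This preserves cup products up to sign. We obtain a subspace of $H^1(S;\mathbb E)$ of dimension $2\dim H^1(F;\mathbb E)$. The cup product is nondegenerate on it, and it annihilates the given loops.

For $\mathbb E=\mathbb R$, the loops therefore lie in a symplectic subspace of dimension $2g-4h=2k-2$. Disjoint loops span an isotropic subspace, of dimension at most $k-1$. This proves (a).

For $\mathbb E=\mathbb L$, the loops span at most $(2g-2)-2(2h-2)=2k-2$ dimensions. This proves (b).

For (c), take a small nonseparating simple loop $\ell$ as the given collection. The connected surface $S\setminus\ell$ contains $S_1$, so
$$H_2(S,\ell;\mathbb L)\cong H^0(S\setminus\ell;\mathbb L)=0 .$$
Hence $H_1(\ell;\mathbb L)\cong\mathbb R$ injects into $H_1(S;\mathbb L)$. ∎

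**The scheme.** Put $Q=[-1,1]\times[0,1]$ and $P=\Delta^{k-1}\times\Delta^{k-1}\times Q$, with coordinates $(\alpha,\beta,s,\tau)$.

For $s\ge0$, take the double at level $\tau$ with arc lengths
$$(s\alpha_1,\ (1-s)\beta_1,\ \dots,\ s\alpha_k,\ (1-s)\beta_k).$$

For $s\le0$, use the lengths $(0,\beta_1,\dots,0,\beta_k)$, so that the holes are tiny, and pull the two sheets apart as follows. Put
$$\tau_1=(1+s)\tau,\qquad \tau_2=\tau-s(1-\tau).$$
The lower sheet lies at level $\tau_1$. The upper sheet is a graph, at level $\tau_1+\nu$ within distance $r$ of the holes and at level $\tau_2+\nu$ beyond distance $2r$. Here $\nu\ll r$, and $r$ is so small that the transition regions have negligible area. All areas remain below $2A_0+1$.

Let $P_0$ be the part of $P$ where $s\ge0$ and $\tau\in\{0,1\}$. The initial areas there can be made arbitrarily small. By the relative isoperimetric inequality, we may take $a$ below the area of every surface with $v=0$.

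The loop conditions are:

- $\gamma_{2i-1}$ is small where $\alpha_i=0$, and $\gamma_{2i}$ is small where $\beta_i=0$;
- where $s=1$, and where $(s,\tau)\in\partial Q$ with $s\le0$, there are $k$ disjoint independent small loops.

The initial families satisfy the second condition. For $s=1$, use the $k$ bridges, which are independent because $C$ is nonseparating. In the other case $\tau_1=0$ or $\tau_2=1$, and we use $k-1$ holes and one meridian of the collapsed sheet.

**Proposition 6.2.** *This scheme is essential.*

*Proof.* By Lemma 6.1(a) and the choice of $a$, we have $v\ne0$ over $\partial Q$ throughout any $\varepsilon_0$-admissible homotopy.

For an initial family, $v$ has winding number $\pm1$ on $\partial Q$. Indeed, its signs are $(-,-)$ for $s\ge0$ and $(+,+)$ for $s=-1$. The side $\tau=0$ fills $Y_1$ before $Y_2$, and the side $\tau=1$ fills $Y_2$ before $Y_1$.

Suppose that all members of an $\varepsilon_0$-admissible family are $\varepsilon_0$-thin. Give a nonzero class in $H_1(S;\mathbb L)$ colour $i<2k$ if $i$ is the least index for which it lies in the span of $\gamma_1,\dots,\gamma_i$. Give it colour $2k$ if there is no such index. Classes of distinct colours are independent, and $\gamma_i$ has colour $i$.

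Let $U_i$ be the open set of $z$ for which $S_z$ has an $\varepsilon_0$-small loop of colour $i$. By Lemma 6.1(c), these sets cover $\{v=0\}$. Put $\rho^0=(\alpha_1,\beta_1,\dots,\alpha_k,\beta_k)$. Then $\{\rho^0_i=0\}\subset U_i$.

Choose continuous functions $\rho_i\ge0$ whose zero sets cover $\{v=0\}$ and satisfy
$$\{\rho_i^0=0\}\subset\{\rho_i=0\}\subset U_i .$$
Define
$$R(\rho)=\big(\rho_i-\min(\rho_1,\rho_2)\big)_{i=3}^{2k}\in\mathbb R^{2k-2}.$$
If $\rho\ge0$ has a zero entry and $R(\rho)=0$, then at least $2k-1$ entries of $\rho$ vanish. By Lemma 6.1(b), the map $(R(\rho),v):P\to\mathbb R^{2k}$ therefore has no zero. So its degree on $\partial P$ is zero.

Now move $\rho$ linearly to $\rho^0$. At positive times, over $\partial(\Delta^{k-1}\times\Delta^{k-1})$, the interpolated vector has a zero entry and at least two positive entries. So $R$ does not vanish there. Next undo the admissible homotopy. No zero appears on $\partial P$ during either deformation. The degree is thus the winding number of $v$ times the degree of $R(\rho^0)$.

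Finally, deform $\min(\alpha_1,\beta_1)$ linearly to $\alpha_1$ in the formula for $R(\rho^0)$. At all times the only zero is the point where all $\alpha_i$ and $\beta_i$ equal $1/k$. The final map is an affine isomorphism. So the degree is $\pm1$, a contradiction. ∎

**Proof of Theorem A.** Propositions 5.1 and 6.2, with Theorem 3.1, give genus $g$ minimal surfaces in $M_j$ of area less than $2A_0+2$. Corollary 4.3 then gives one in $\operatorname{int}N\subset M$. ∎

## 7. Five tori

Let $g=1$, so that $M_j\cong S^3\subset\mathbb R^4$. Fix a small $\varepsilon_0$.

Let $S$ be a torus with sides $\Omega^\pm$. Let $\mu^\pm\in H_1(S)$ be the nonzero class that dies in $\Omega^\pm$. Then $\mu^+\cdot\mu^-=1$. For a small open ball $B$, Mayer–Vietoris gives compatible splittings
$$H_1(S\cap B)=H_1(\Omega^+\cap B)\oplus H_1(\Omega^-\cap B),\qquad H_1(S)=H_1(\Omega^+)\oplus H_1(\Omega^-).$$
So the image of $H_1(S\cap B)$ in $H_1(S)$ is spanned by a subset of $\{\mu^+,\mu^-\}$.

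Let $r^\pm(S)$ be the infimum of the radii of balls for which this image contains $\mu^\pm$. Put $\varphi^\pm=\max(\varepsilon_0-r^\pm,0)$. These functions are continuous, and at least one is positive on each $\varepsilon_0$-thin torus.

Any ball carrying $\mu^+$ meets any ball carrying $\mu^-$. So, where both functions are positive, a partition of unity gives a continuous point $p(S)\in S^3$ within $O(\varepsilon_0)$ of all such balls of radius less than $\varepsilon_0$. Put
$$\xi=(\varphi^+-\varphi^-,\ \varphi^+\varphi^-\,p).$$
This is a section of $\lambda\oplus\mathbb R^4$, where $\lambda$ is the line bundle defined by the choice of side. It is nonzero on $\varepsilon_0$-thin tori.

**Lemma 7.1.** *Let $P$ be a bundle of $5$-balls over a closed connected manifold $B$, and let the loop condition be thinness on $\partial P$. Suppose that:*

1. *for each initial family, the boundary of a fibre is a union of contractible subcomplexes $V^\pm$, with $\varphi^\pm>0$ on $V^\pm$, and $p:V^+\cap V^-\to S^3$ is nonzero on $H_3$;*
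2. *there are classes $\omega_1,\dots,\omega_l\in H^1(B)$ with nonzero product, each factoring through the monodromy action of $\pi_1B$ on $H_1(S;\mathbb Z)$.*

*Then the scheme is $l$-essential.*

*Proof.* The map $\xi/|\xi|$ sends $V^+$ and $V^-$ into the complements of opposite poles of $S^4$. By Mayer–Vietoris and 1, it has odd degree on the boundary of a fibre. This persists under admissible homotopy.

Let $T\supset\partial P$ be the open set of thin members of an admissible family. The mod $2$ relative Euler class $e\in H^5(P,T)$ of $\xi$ restricts to the Thom class in $H^5(P,\partial P)$. So $e\,\omega_1\cdots\omega_l\ne0$ in $H^*(P,\partial P)$.

Each $\omega_i$ vanishes on untwisted sets. If $l$ such sets covered $P\setminus T$, this product would come from $H^*(P,P)=0$. ∎

**Proof of Theorem B.** Let the metric on $S^3$ be bumpy. Suppose that $M_j$ has an $l$-essential scheme with $\Lambda$ independent of $j$. By Theorem 3.1 and Corollary 4.3, we get $l+1$ distinct minimal tori in $M_j$, which subconverge smoothly to minimal tori in $\operatorname{int}N$. The limits are nondegenerate, so they are distinct by the implicit function theorem. We take $P_0=\emptyset$ in both cases below.

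*Case 1: there is no stable minimal sphere.* Then $N=S^3$. Let $B\cong\mathbb{RP}^2\times\mathbb{RP}^2$ be the space of Clifford tori. Its fundamental group $\mathbb Z_2^2$ acts faithfully on $H_1(T^2;\mathbb Z)$, through $-\mathrm{id}$ and the exchange of the two factors. So condition 2 holds with $l=4$.

For $T\in B$, let $T_r$ be the parallel torus at signed round distance $r$. For $v$ in the open unit ball of $\mathbb R^4$, let
$$G_v(x)=\frac{1-|v|^2}{|x-v|^2}(x-v)-v$$
be the conformal dilation of $S^3$. The initial families are $G_v(T_r)$, for $|r|\le\pi/4-\nu'$ and $|v|\le1-\nu$, with $\nu\ll\nu'$. These tori are algebraic of bounded degree, so their areas are uniformly bounded.

At any fixed positive distance from $v/|v|$, the maps $G_v$ are uniformly Lipschitz, and they approach the constant $-v$ as $|v|\to1$. So where $|v|=1-\nu$, coordinate circles of both kinds have tiny images near $-v$. Where $|r|$ is maximal, one of the short coordinate circles has tiny image for every $v$.

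Take $V^\pm$ to be the two halves $r\ge0$ and $r\le 0$ of the boundary of a fibre. On their intersection, $p$ is close to the antipodal map. So condition 1 holds, and we obtain five tori.

*Case 2: there is a stable minimal sphere.* Each of its two sides contains a block as in Lemma 4.1. It suffices to find three tori in each block.

Use the family of §5.2 with $g=1$. Rotate the arcs, by an amount depending affinely on $x$, so that the midpoints of the two holes are symmetric about $0\in\mathbb R/\mathbb Z$. The family can then be made equivariant under the group $G\cong\mathbb Z_2^2$ of half-turns about the coordinate axes of $F=S^2$.

Rotating $S^2$ before applying $\sigma$ gives a family over
$$P=SO(3)\times_G(\Delta\times Q),\qquad B=SO(3)/G,$$
with areas still below $2A_0+1$. Condition 1 holds with the sets $V_1,V_2$ of Proposition 5.1, by Step 3 of its proof. The extra rotation does not change the degree computed there.

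The polar half-turn acts on a symmetric double as an involution with four fixed points, and hence acts as $-\mathrm{id}$ on $H_1(S;\mathbb Z)$. So some nonzero character $\omega$ of $G$ factors through the monodromy.

This class is the pullback of the generator of $H^1(\mathbb{RP}^2)$ under one of the three projections of the flag manifold $B$ to $\mathbb{RP}^2$. These projections are projective line bundles, so they are injective on cohomology. Thus $\omega^2\ne0$, and condition 2 holds with $l=2$.

Each block therefore contains three minimal tori, and $S^3$ contains at least six. ∎
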